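\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,fullpage}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bx}{\mathbf x}
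\newcommand{\by}{\mathbf y}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\Eis}{Eis}

\title{The degrees of the top-weight rational cohomology of $\cA_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g$, we determine the set of degrees in which $\cA_g$ has nonzero top-weight rational cohomology. For $g\le 17$ we compute all of the top-weight Betti numbers. For $g\ge18$ we give a formula for them in the first $3g-10$ degrees, counted from the middle degree. When $g\ge 18$ is even, the lowest nonzero group has the same dimension as the space of cusp forms of weight $g$ for $\SL_2(\ZZ)$. The proofs pass to the cohomology of $\GL_g(\ZZ)$ and use Franke's filtration, residues of Eisenstein series, and the classification theorem of Chenevier and Lannes.
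\end{abstract}

\maketitle

\section{Introduction}

Write $\cA_g$ for the stack of principally polarized complex abelian varieties of dimension $g$, and $d=d_g=g(g+1)/2$ for its dimension. The \emph{top-weight cohomology} of $\cA_g$ is the quotient $\Gr^W_{2d}H^k(\cA_g;\QQ)$. It vanishes for $k<d$, so we record it in the polynomial
\[
b_g(q)=\sum_{i\ge0}\dim \Gr^W_{2d}H^{d+i}(\cA_g;\QQ)\,q^i .
\]

Brandt, Bruce, Chan, Melo, Moreland and Wolfe \cite{BBCMMW} proved that
\[
b_5=1+q^5,\qquad b_6=q^9,\qquad b_7=(1+q^5)(1+q^9),
\]
and obtained vanishing in a few degrees for $g=8,9,10$. Since then, infinite families of top-weight classes have been constructed from invariant differential forms \cite{Bro,BCGP}. Deng's proof of the Church--Farb--Putman conjecture \cite{Den} implies that there are no top-weight classes above degree $g^2-g$. Ji and Payne \cite{JP} have computed the cohomology of $\cA_4$ and $\cA_5$ in all weights.

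Our first two theorems together decide, for every pair $(g,k)$, whether the top-weight cohomology of $\cA_g$ vanishes in degree $k$. Let $\Sigma$ be the set of sums of distinct terms of $5,9,13,\dots$, including $0$. Its complement in $\ZZ_{\ge0}$ is
\[
\cG=\{1,2,3,4,6,7,8,10,11,12,15,16,19,20,23,24,28,32,36,40\}.
\]

\begin{maintheorem}\label{thm:A}
Let $g\ge18$ and $k=d+i$. Then $\Gr^W_{2d}H^k(\cA_g;\QQ)\ne0$ if and only if $d\le k\le g^2-g$ and none of the following holds:
\begin{enumerate}
\item $g^2-g-k\in\{1,2,3,4,6,7,8\}$;
\item $g$ is odd, $i\in\cG$, and $(g,i)\ne(19,40)$;
\item $g$ is odd, $i\in\{2g-1,2g+3,2g+7\}$, and $i\le 61$;
\item $g$ is even, and either $i<g-1$ or $i-g+1\in\cG\setminus\{2g-8\}$.
\end{enumerate}
\end{maintheorem}

For $g\le17$ we find $b_g$ itself. We use generating series in symbols $\bx_n$ and $\by_n$, with $\bx_0=\by_0=1$, which multiply by the rules $\bx_a\bx_b=q^{ab}\bx_{a+b}$ and $\by_a\by_b=q^{3ab}\by_{a+b}$. Put $\Pi_r=\prod_{l=1}^r(1+q^{4l+1})$ for $r\ge0$, and define polynomials $P^\pm_m$ and $F_m$ in $q$ by
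\begin{equation}\label{eq:PF}
\begin{gathered}
\sum P^+_m\bx_m=\frac{1+\bx_1}{1-\sum_{r\ge0}\Pi_r\bx_{2r+3}},\qquad
\sum P^-_m\bx_m=\frac{1+\bx_2}{1-\sum_{r\ge0}\Pi_r\bx_{2r+4}},\\
\sum F_m\by_m=\frac{1+q\by_1}{1-\sum_{m\ge2}q^{d_m}\prod_{l=2}^{m-1}(1+q^{2l-1})\,\by_m}.
\end{gathered}
\end{equation}

\begin{maintheorem}\label{thm:B}
There are polynomials $W_n$ with nonnegative coefficients such that
\begin{equation}\label{eq:main}
\sum_{g\ge0}b_g\bx_g=\Big(1-\sum_{r\ge0}\Pi_r\bx_{2r+3}-(1+\bx_1)\sum_{n\ge12}W_n\bx_n\Big)^{-1}.
\end{equation}
The first six, which determine $b_g$ for all $g\le17$, are
\begin{align*}
W_{12}&=q^{11}P^-_{10},\qquad W_{13}=q^{21}P^+_9,\qquad W_{14}=q^{24}F_3P^-_8,\qquad W_{15}=(q^{28}F_4+q^{63})P_7^+,\\
W_{16}&=q^{30}F_5P_6^-+q^{67}P_6^++q^{15}P^-_{14}+2q^{50}P^+_{10}+q^{59}P_8^-+q^{39}F_3P_8^+,\\
W_{17}&=(q^{30}F_6+2q^{78}F_3+q^{95})P_5^++2\big(q^{71}P_9^++q^{75}P_8^-+q^{78}P_6^++q^{62}F_3P_6^-\big)\\
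&\qquad+q^{29}P^+_{13}+2q^{52}P^-_{10}+q^{50}P_9^+ .
\end{align*}
\end{maintheorem}

\noindent The cases $8\le g\le12$ are written out in Table~\ref{tab:small}.

\begin{table}[h]
\begin{tabular}{|c|l|}
\hline
$g$& degrees $k$\\ \hline
8&$51^2,56^2$\\
9&$45,50,54,58,59,63,67,72^2$\\
10&$76^2,80,81^2,85^4,90^3$\\
11&$66,71,75,79,80,83,84,88^2,92,93,96,97,101,105^4,110^4$\\
12&$89,94,98,102,103,105^3,107,110^3,111,113^4,114^3,116,118^8,119^3,$\\
&$121,122^2,123^4,127^6,132^5$\\ \hline
\end{tabular}
\medskip
\caption{The nonzero groups $\Gr^W_{2d}H^k(\cA_g;\QQ)$. A superscript gives the dimension when it exceeds $1$.}\label{tab:small}
\end{table}

Let $a_k$ be the dimension of the space of cusp forms of weight $k$ for $\SL_2(\ZZ)$. Let $a'_g$ be the number of level one cuspidal representations of $\PGL_4$ with infinitesimal character $\{\pm\frac{g-1}2,\pm\frac{g-3}2\}$.

\begin{maintheorem}\label{thm:C}
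Let $g\ge18$. Modulo $q^{3g-10}$,
\[
b_g\equiv\begin{cases}
a_g\,q^{g-1}\Pi_{(g-6)/2}+a_{g-2}\,q^{3g-12}&\text{if $g$ is even,}\\
\Pi_{(g-3)/2}+q^{2g-5}\big(a_{g-1}+a_{g-1}^2q^2+a'_g(q+q^2)\big)\Pi_{(g-7)/2}&\text{if $g$ is odd.}
\end{cases}
\]
\end{maintheorem}

We do not compute all of the Betti numbers for $g\ge18$. The product formula behind Theorem~\ref{thm:B} requires certain central $L$-values to be nonzero, and the central value of the cusp form of weight $18$ vanishes. For large $g$ the Betti numbers also depend on cuspidal representations that have not been classified. Theorem~\ref{thm:A} is unconditional because we show that neither phenomenon affects the set of degrees.

\medskip
\noindent{\bf Relationship with earlier automorphic work.}
The polynomials $P^\pm_m$ describe the part of $H^*(\SL_m(\ZZ);\CC)$ with the cuspidal support of the constant functions. That part was computed by Franke \cite{Fr08}, whose complex of invariant forms is the model for Section~\ref{sec:complex}. Grbac and Grobner \cite{GG25} used the Chenevier--Lannes classification to restrict the other cuspidal supports, and the cases $g\le11$ of Theorem~\ref{thm:B} are implicit in these two papers. If the $W_n$ are omitted, then \eqref{eq:main} is the series of the tensor algebra on canonical forms considered in \cite{BCGP}. The description of cuspidal supports by tilings, their separation into components, and the use of a weighted count to bound degrees all appear in \cite{Den}; Proposition~\ref{prop:high} is a sharper bound of that kind. To get exact answers we also need the differentials in Franke's spectral sequence for supports containing cusp forms.

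\medskip
Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:comparison} resolves the space of automorphic forms by induced modules, and Section~\ref{sec:complex} deduces \eqref{eq:main}. Section~\ref{sec:bounds} controls the highest and lowest terms of $W_n$. The three theorems are proved in Section~\ref{sec:computations}.

\section{Preliminaries}\label{sec:prelim}

\subsection{From $\cA_g$ to $\GL_g(\ZZ)$}
Put $c_n(q)=\sum_i\dim H^i(\GL_n(\ZZ);\det^{n+1}\otimes\QQ)\,q^i$. Building on the inflation complex of \cite{BBCMMW}, it is shown in \cite[\S1.3]{BCGP} that $\bigoplus_nH_*(\GL_n(\ZZ);\mathrm{St}_n\otimes\QQ)$ is the tensor product of $\bigoplus_g (W_0H_c^*(\cA_g))^\vee$ with an exterior algebra on the generator of $H_0(\GL_1(\ZZ);\QQ)$. Here $W_0H_c^j(\cA_g)$ is placed in rank $g$ and degree $j-g$. By Poincar\'e and Borel--Serre duality, this says that $c_n=b_n+q^{n-1}b_{n-1}$, that is,
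\begin{equation}\label{eq:inflation}
\sum c_n\bx_n=(1+\bx_1)\sum b_g\bx_g .
\end{equation}

\subsection{Tiles and tilings}

\begin{definition}
A \emph{tile} of rank $r$ is a representation $x=\pi_x|\det|^{c_x}$, with $\pi_x$ a level one cuspidal automorphic representation of $\PGL_r$ over $\QQ$, whose infinitesimal character is a set $I(x)$ of $r$ distinct integers. The number $c_x$ is its \emph{center}, and $\max I(x)-\min I(x)$ is its \emph{width}. Tiles of rank one are called \emph{trivial}. A \emph{tiling} of size $n$ is a set $\tau$ of tiles such that the sets $I(x)$ partition $\{1,\dots,n\}$.
\end{definition}

By Clozel's purity lemma \cite[Lemme 4.9]{Clo}, $\pi_{x,\infty}$ is tempered and $I(x)$ is symmetric about $c_x$. Thus $I(x)$ is a union of \emph{pieces}: the \emph{arcs} $\{c_x\pm w/2\}$, of \emph{length} $w>0$, and the \emph{point} $c_x$ if $r$ is odd. The representation $x_\infty$ is induced from a twisted discrete series of $\GL_2(\RR)$ for each arc and a character for the point. The \emph{depth} of a point in a tiling is the number of arcs that enclose it.

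\begin{fact}\label{fact:CL}
Tiles of rank two and width $w$, with a given center, correspond to normalized cuspidal eigenforms of weight $w+1$ for $\SL_2(\ZZ)$. In particular $w$ is odd, $w\ge11$ and $w\ne13$. By \cite[Theorem F]{CL}, a tile of rank at least three and width at most $22$ either has rank three and width $22$, or has rank four and arc lengths $(19,7)$, $(21,5)$, $(21,9)$ or $(21,13)$.
\end{fact}

The cusp forms of weights $12$ and $16$ are positive on the imaginary axis, so their central $L$-values are nonzero.

An \emph{edge} of $\tau$ is a pair $\{x,x|\det|\}\subset\tau$. Let $E$ be the set of edges. The components of the graph $(\tau,E)$ are the \emph{chains} of $\tau$. For $J\subset E$, the components of $(\tau,J)$ are the \emph{segments} of $J$. The \emph{length} of a segment $A$ is its number of tiles, and its center $c_A$ is the mean of their centers. Put $I(A)=\bigcup_{x\in A}I(x)$ and $n_A=|I(A)|$.

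For disjoint segments $A$ and $C$, count the pairs $(a,b)\in I(A)\times I(C)$ with $a<b$, and those with $a>b$. Let $\crs(A,C)$ be the smaller count and $M(A,C)$ the larger. Call $A$ and $C$ \emph{balanced} if the counts agree.

\begin{lemma}\label{lem:cross}
\begin{enumerate}
\item If $c_x\ge c_y$, then $\crs(x,y)$ counts the pairs with $a<b$. A pair of pieces contributes $2$ if they are nested arcs, $1$ if they are crossing arcs or a point inside an arc, and $0$ otherwise. If $x$ and $y$ are balanced, then in each pair of pieces one encloses the other.
\item For distinct chains $X$ and $Y$, either all pairs in $X\times Y$ are balanced, or every center in one chain exceeds every center in the other.
\item For disjoint segments, $\crs(A,C)=\sum_{x\in A,\,y\in C}\crs(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by inspecting two pieces. If $x$ and $x|\det|$ lie in $X$, then for $a\in I(x)$ the integers $a$ and $a+1$ lie on the same side of any $b\in I(Y)$. So the two counts for $(x,y)\in X\times Y$ depend only on $X$ and $Y$. With (1), this gives (2) and (3).
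\end{proof}

\subsection{Segments and Franke's theorem}
Let $A$ be a segment of $m$ tiles of rank $2p+\eta$, with $\eta\in\{0,1\}$. Form the Eisenstein series of its tiles in decreasing order. By \cite{MW89}, its iterated residue along the edges of $A$ realizes the unique irreducible quotient of the induced representation. This quotient is a twist of a discrete automorphic representation, and the discrete spectrum of the general linear group consists of such residues.

Let $S_A$ be the archimedean component of this quotient. Up to twist it is unitary, and it is cohomologically induced from a character of $\GL_m(\CC)^p\times\GL_m(\RR)^\eta$ \cite{Spe}. Put
\[
\delta_A=pm^2+\eta d_m,\qquad R_A=(d_{n_A}-\delta_A)/2 .
\]
By \cite{VZ}, the $(\mathfrak{sl}_{n_A},\mathrm O(n_A))$-cohomology of $S_A$ or its dual, with any finite-dimensional coefficients, lies in degrees between $R_A$ and $d_{n_A}-1-R_A$. Two tiles of rank $r$ in one chain have $\crs=\binom r2$, and a direct count gives
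\begin{equation}\label{eq:R}
R_A=\#\{\text{arcs of }A\}+\sum_{\text{pairs of pieces of }A}\crs .
\end{equation}

Let $\fg=\mathfrak{gl}_n$, $K=\mathrm O(n)$ and $\chi=\mathrm{sgn}(\det)^{n+1}|\det|^{-(n+1)/2}$. Let $\cF$ be the space of automorphic forms on $\GL_n(\ZZ)\backslash\GL_n(\RR)$ with generalized infinitesimal character $\{1,\dots,n\}$. We allow polynomials in $\log|\det|$; in cohomology this has the same effect as dividing by the positive scalars. For $J\subset E$, let $\Eis_J$ be the Eisenstein series induced from the discrete representations of the segments of $J$, listed by nonincreasing center and twisted by $|\det|^{\lambda_A}$. The \emph{main value} of a meromorphic function at $\lambda=0$ is the constant term of its Laurent expansion along a generic line.

\begin{theorem}[{\cite[Theorems 14 and 18]{Fr98}, \cite{FS}; see \cite[\S2]{GG24} for $\GL_n$}]\label{thm:franke}
We have
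\[
H^*(\GL_n(\ZZ);{\det}^{n+1}\otimes\CC)=H^*(\fg,K;\cF\otimes\chi),
\]
and $\cF=\bigoplus_\tau\cF_\tau$ according to cuspidal support, where $\tau$ runs over the tilings of size $n$. There are a finite decreasing filtration $\cF^p_\tau$ of $\cF_\tau$ and integers $T(J)$, strictly increasing with $J\subset E$, with the following property. The main values at $0$ of the derivatives of $\Eis_J$ lie in $\cF_\tau^{T(J)}$, and they identify $\cF_\tau^p/\cF_\tau^{p+1}$ with the direct sum, over $T(J)=p$, of the induced representation tensored with $\CC[\partial/\partial\lambda_A]$.
\end{theorem}

Here $T$ increases because merging segments averages their exponents. The colimit in Franke's theorem is a direct sum because the segments of $J$ are pairwise distinct. We write $c_\tau$ for the Poincar\'e polynomial of $H^*(\fg,K;\cF_\tau\otimes\chi)$, so that $c_n=\sum_\tau c_\tau$.

\section{A comparison theorem for $\cF_\tau$}\label{sec:comparison}

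Fix a tiling $\tau$ and order its tiles by nonincreasing center. Another ordering \emph{inverts} the pairs on which it differs from this one. Let $\cO$ be the ring of convergent power series in variables $\lambda_x$, $x\in\tau$. For an edge $e=\{x,x|\det|\}$ put $z_e=\lambda_{x|\det|}-\lambda_x$, and write $z_J=\prod_{e\in J}z_e$. Let $o(x,y)$ be the order of vanishing of $L(s,\pi_x\times\pi_y^\vee)$ at $s=\frac12$.

\begin{lemma}\label{lem:rankone}
Let $x\ne y$ in $\tau$, with $c_x\ge c_y$. Near $\lambda=0$, the standard intertwining operator on the level one vectors of $x|\det|^{\lambda_x}\times y|\det|^{\lambda_y}$ has the form $u\cdot(\lambda_x-\lambda_y)^oN$, with $u\in\cO^\times$ and $N$ holomorphic. Here $o=-1$ if $\{x,y\}$ is an edge, $o=o(x,y)$ if $c_x-c_y=\frac12$, and $o=0$ otherwise. If $x$ and $y$ are balanced, then $N$ is invertible.
\end{lemma}

\begin{proof}
Put $s=c_x-c_y+\lambda_x-\lambda_y$, and let $\Lambda$ be the completed $L$-function of $\pi_x\times\pi_y^\vee$. Up to a constant the operator is $\Lambda(s)\Lambda(s+1)^{-1}N$, where the normalized archimedean operator $N$ is holomorphic and nonzero for $\operatorname{Re}s\ge0$ \cite{MW89}. The function $\Lambda$ has no zeros outside $0<\operatorname{Re}s<1$ \cite{Sha}. It is entire, except for simple poles at $0$ and $1$ when $\pi_x=\pi_y$. This gives the value of $o$.

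The operator $N$ is a product of operators for pairs of pieces. If $x$ and $y$ are balanced, these pieces have lengths $w>v\ge0$ with $c_x-c_y<(w-v)/2$. Their local $L$-factor is a product of factors $\Gamma_\CC(\,\cdot+(w\pm v)/2)$, so it is finite at $1-(c_x-c_y)$. The representation induced from the two pieces is therefore irreducible \cite[Proposition 5.3]{CS}, and its normalized operator is invertible. The same argument is used for balanced pairs in \cite{HR}.
\end{proof}

List the chains by nonincreasing center, and list the segments within each chain by decreasing center. Put $\cO_J=\cO/(z_e:e\in J)$; it has one variable $\lambda_A$ for each segment. Let $\cI_J$ be the $(\fg,K)$-module of germs over $\cO_J$ of $K$-finite sections of the representation induced from the $S_A|\det|^{\lambda_A}$, in this order. There are compatible quotient maps $\cI_J\to\cI_{J'}$ for $J\subset J'$.

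For segments $A$ and $C$, let $\nu(A,C)$ be the number of \emph{adjacent} pairs, that is, pairs $(x,y)\in A\times C$ with $|c_x-c_y|=\frac12$. Define
\[
h_J=\prod_{A,C}(\lambda_A-\lambda_C)^{\,o(A,C)\lfloor\nu(A,C)/2\rfloor}\in\cO_J .
\]
Here $A$ runs over the segments whose tiles have integral centers, $C$ runs over the other segments, and $o(A,C)$ is the common value of $o(x,y)$. Since $\nu$ is additive, $h_{J\cup e}/h_J$ is a homogeneous polynomial in $\cO_{J\cup e}$. Either it equals $1$, or it has positive degree. In the second case we call the step $J\subset J\cup e$ \emph{blocked}. Let $r_e\colon\cI_J\to\cI_{J\cup e}$ be the quotient map multiplied by $h_{J\cup e}/h_J$. These maps commute with each other.

\begin{proposition}\label{prop:residue}
There are $\cO_J$-linear $(\fg,K)$-maps $\cE_J$, from $\cI_J$ to germs of meromorphic families of automorphic forms, such that:
\begin{enumerate}
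\item $\cE_J$ is $\Eis_J$ composed with an isomorphism of modules of germs;
\item $z_{E\setminus J}\,\cE_J(f)$ is holomorphic;
\item $(z_e\cE_J(f))|_{z_e=0}=\cE_{J\cup e}(r_ef)$ for $e\notin J$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rankone}, the operators $N$ identify the modules of germs for all orderings of $\tau$ that invert only balanced pairs. By Lemma~\ref{lem:cross}(2), the ordering that defines $\cI_\emptyset$ is one of these. Let $\cE_\emptyset$ be $\Eis_\emptyset$ transported to $\cI_\emptyset$.

The cuspidal constant terms of $\cE_\emptyset(f)$ have one summand for each ordering $\sigma$ of $\tau$. By Lemma~\ref{lem:rankone}, this summand is a holomorphic multiple of
\begin{equation}\label{eq:ct}
\prod_{\text{inverted edges }e}z_e^{-1}\prod_{\text{inverted adjacent pairs }\{x,y\}}(\lambda_x-\lambda_y)^{o(x,y)} .
\end{equation}
An automorphic form is determined by its cuspidal constant terms, so these control the zeros and poles of a family \cite[I.3.4, IV.1.9]{MW95}. Hence $z_E\cE_\emptyset(f)$ is holomorphic. Let $\rho_J(f)$ be the restriction of $z_J\cE_\emptyset(f)$ to the locus where $z_e=0$ for all $e\in J$.

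Let $\sigma_J$ list the segments of $J$ by nonincreasing center, and each segment in decreasing order. It too inverts only balanced pairs. The adjacent pairs between two segments $A$ and $C$ form a path, along which the larger center lies alternately in $A$ and in $C$. If $c_A\ge c_C$, it lies in $A$ at least as often as in $C$. So $\sigma_J$ inverts exactly $\lfloor\nu(A,C)/2\rfloor$ of these pairs. Apply the functional equation to pass to the ordering $\sigma_J$, form that Eisenstein series in stages, and take the residues inside the segments. We obtain
\[
\rho_J(f)=h_J\,\Eis_J(uN_J\bar f),
\]
where $\bar f$ is the image of $f$ in $\cI_J$ and $u\in\cO_J^\times$. The isomorphism $N_J$ permutes whole segments, which is why it and its inverse descend to the quotients. Define $\cE_J(\bar f)=\rho_J(f)/h_J$. Then (1) and (3) hold.

For (2), consider the constant terms of $z_{E\setminus J}\rho_J(f)$. Only orderings $\sigma$ that invert every edge of $J$ contribute. Two consecutive adjacent pairs on the path between $A$ and $C$ have the form $\{x,y\}$ and $\{y,x|\det|\}$, with $\{x,x|\det|\}\in J$. So $\sigma$ inverts at least one of the two. It therefore inverts at least $\lfloor\nu(A,C)/2\rfloor$ pairs on the path, and its summand is divisible by $h_J$ by \eqref{eq:ct}.
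\end{proof}

Complete the $z_e$ to a coordinate system $(z_s)_{s\in S}$ by adding one $\lambda_x$ from each chain, and order $S\supset E$. Define a complex of $(\fg,K)$-modules by
\[
\cK^p=\bigoplus_{\substack{J\subset E,\ L\subset S\setminus J\\ |J|+|L|=|S|+p}}\cI_J[z_L^{-1}],\qquad p\le0 .
\]
For $s\notin J\cup L$, the differential adds $s$ to $L$ by localization, with the sign $(-1)^{\#\{s'\in J\cup L:\,s'<s\}}$. If $s\in E$, it also adds $s$ to $J$ by the map $r_s$, with the opposite sign.

\begin{theorem}\label{thm:resolution}
Send $f\in\cI_J[z_{S\setminus J}^{-1}]$ to the coefficient of $z_{S\setminus J}^{-1}$ in $\cE_J(f)$. This makes $\cK^\bullet$ a resolution of $\cF_\tau$.
\end{theorem}

\begin{proof}
The map kills the image of $\cK^{-1}$, by parts (2) and (3) of Proposition~\ref{prop:residue}. Filter $\cK^\bullet$ by $T(J)$. The graded pieces are sums of the \v Cech complexes of the free $\cO_J$-modules $\cI_J$ with respect to their coordinates. Each has cohomology only in degree $0$, equal to the induced representation tensored with the span of the monomials with all exponents negative.

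A Laurent coefficient of $\Eis_J$ in which some $z_e$ has exponent $-1$ is a Laurent coefficient of $\cE_{J\cup e}$. Up to such coefficients, the main value of $\partial^\alpha \Eis_J$ is $\alpha!$ times the coefficient of $z^\alpha$. By descending induction on $J$, all Laurent coefficients of $\cE_J$ lie in $\cF_\tau^{T(J)}$, and those with a negative exponent lie in $\cF_\tau^{T(J)+1}$. So our map is filtered. By Proposition~\ref{prop:residue}(1) and Theorem~\ref{thm:franke}, it induces isomorphisms on the graded pieces.
\end{proof}

\section{The chain complex of a tiling}\label{sec:complex}

\subsection{The complex $D(\tau)$}
The cochains $C^*(\fg,K;\cI_J\otimes\chi)$ are finitely generated $\cO$-modules, so passing to their continuous duals is exact. The group $K$ acts on $\bigwedge^{d_n}(\fg/\mathfrak k)$ by $\det^{n+1}$. Hence the dual complex is
\begin{equation}\label{eq:dual}
C^{d_n-*}\Big(\fg,K;\operatorname{Ind}\bigotimes_AU_A[\ell_A]\Big),\qquad U_A=S_A^\vee|\det|^{(n+1)/2}.
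\end{equation}
Here $\ell_A$ is the function $\log|\det|$ on $\GL_{n_A}(\RR)$, and $\lambda_A$ acts by $\partial/\partial\ell_A$ up to sign.

Let $\fn_J$ be the nilradical of the inducing parabolic. By Frobenius reciprocity, \eqref{eq:dual} is the complex of the Levi subgroup with coefficients tensored with $\bigwedge^*\fn_J^\vee$, as in \cite[III.3]{BW}. By Kostant's theorem \cite{Kos}, exactly one irreducible constituent $V_J=\bigotimes_AV_A$ of $\bigwedge^*\fn_J^\vee$ has the infinitesimal character needed for nonzero cohomology, and it occurs once. To describe it, write the sets $I(A)$ in a row, in the order of the segments and each in decreasing order. The highest weight vector of $V_J$ is the wedge of the root covectors for the increasing pairs in this row. By Lemma~\ref{lem:cross}, it has degree $\sum_{\{A,C\}}\crs(A,C)$.

Projection onto $V_J$ is therefore a quasi-isomorphism from \eqref{eq:dual} to a shift of $\bigotimes_A(H_A\otimes\Omega_A)$. Here $\Omega_A$ is the polynomial de Rham complex in $\ell_A$, and
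\[
H_A=C^*(\mathfrak{sl}_{n_A},\mathrm O(n_A);U_A\otimes V_A).
\]
The complex $H_A$ has zero differential, because $U_A$ is unitary up to twist \cite[II.3.1]{BW}.

Suppose that $e$ joins the segments $A$ and $A'$ of $J$. The transpose of $\cI_J\to\cI_{J\cup e}$ restricts a cochain to the smaller parabolic. It then applies the evaluation map $\mathrm{ev}\colon U_{A\cup A'}\to U_A\otimes U_{A'}$ of the embedding $U_{A\cup A'}\subset U_A\times U_{A'}$. Write $\fn_J=\fn'\oplus\fn_{J\cup e}$. By Kostant's theorem for the larger Levi subgroup, the unique copy of $V_J$ lies in $\bigwedge^*\fn'^\vee\otimes V_{J\cup e}$. So the transpose descends to a map
\begin{equation}\label{eq:res}
H_{A\cup A'}\otimes\Omega_{A\cup A'}\longrightarrow (H_A\otimes\Omega_A)\otimes(H_{A'}\otimes\Omega_{A'}),
\end{equation}
tensored with the identity on the other factors.

Let $D(\tau)=\bigoplus_J\bigotimes_A(H_A\otimes\Omega_A)$ be the resulting total complex. Its component from $J\cup e$ to $J$ is the differential operator $h_{J\cup e}/h_J$ followed by \eqref{eq:res}. A tensor of elements of the $H_A$ of degrees $j_A-1$ is given the degree
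\begin{equation}\label{eq:degree}
j=\sum_Aj_A+\sum_{\{A,C\}}\crs(A,C).
\end{equation}
Note that $R_A+1\le j_A\le d_{n_A}-R_A$.

\begin{proposition}\label{prop:D}
We have $c_\tau=\sum_j\dim H^j(D(\tau))\,q^{d_n-j}$.
\end{proposition}

\begin{proof}
The calculation above shows that $H^*(\fg,K;\cI_J\otimes\chi)$ is finite-dimensional. It is thus killed by inverting any coordinate. So in Theorem~\ref{thm:resolution} the terms with $L\neq\emptyset$ can be discarded. What remains is $\cI_J$ in degree $|J|-|S|$, and $|S|-|J|$ is the number of segments of $J$. Now dualize.
\end{proof}

\subsection{Chains of rank one and two}
Let $\xi_l$ be exterior generators of degree $2l-1$, and let $t$ have degree $0$. Define algebras
\[
\mathsf R^+=\bigoplus_{m\ge0}{\textstyle\bigwedge}(\xi_l: l\text{ odd},\ 3\le l\le m)\,t^m,\qquad
\mathsf R^\CC=\bigoplus_{m\ge0}{\textstyle\bigwedge}(\xi_l: 2\le l\le m)\,t^m,
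\]
and let $\mathsf R^-\subset\mathsf R^+$ be the part with $m$ even. For a chain $X$ of length $m$, let $B(X)$ be the part of $t$-degree $m$ in the reduced bar complex of:
\begin{itemize}
\item $\mathsf R^+$, if $X$ is trivial and of even depth;
\item $\mathsf R^-$, with degrees raised by $m$, if $X$ is trivial and of odd depth;
\item $\mathsf R^\CC$, with degrees raised by $d_m$, if the tiles of $X$ have rank two.
\end{itemize}
The summands of $B(X)$ are indexed by the ways of cutting $X$ into segments.

\begin{proposition}\label{prop:bar}
Let $X$ be a chain of tiles of rank at most two. For its segments, \eqref{eq:res} sends $H_{A\cup A'}$ into $H_A\otimes H_{A'}$. The complex formed by these maps is dual to $B(X)$.
\end{proposition}

\begin{proof}
Let $\omega_l$ denote the invariant form $\operatorname{tr}((Y^{-1}dY)^{2l-1})$ on positive definite symmetric or Hermitian matrices $Y$. For $l\ge2$ it is pulled back from the quotient by the scalars. Its restriction to block diagonal matrices is $\omega_l\otimes1+1\otimes\omega_l$.

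\emph{Rank one.} Let $A$ have length $m$. Then $V_A$ is a power of the determinant. The exponent has the parity of the number of increasing pairs containing a given element of $I(A)$, and this number is the depth. For even depth, $H_A$ is the exterior algebra on the $\omega_l$ with $l$ odd and $3\le l\le m$. For odd depth, $H_A$ is zero if $m$ is odd, and is that algebra times the Euler form of degree $m$ if $m$ is even; see \cite[\S7]{Fr08}. The map \eqref{eq:res} is restriction of forms. The Euler form restricts to the product of the Euler forms, or to zero if the blocks have odd size. The claim follows.

\emph{Rank two.} Let the tiles have width $w$, and let $A$ have length $m$. Then $V_A$ has highest weight $((w-m)^m,0^m)$ up to a power of the determinant. Grade all representations by the characters of the central circle of $\mathrm U(m)\subset\mathrm O(2m)$; we call this grading the \emph{charge}. Let $\fu$ and $\mathfrak l$ be the parts of $\mathfrak{gl}_{2m}(\CC)$ of charge $2$ and $0$, and let $\fp$ be the space of symmetric matrices. Let $\zeta_A$ generate $\bigwedge^{d_m}(\fu\cap\fp)$.

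We use the following description from \cite[\S\S3, 5]{VZ}. The highest weights of the $\mathrm O(2m)$-types of $U_A$ have all entries at least $w+1$ in absolute value. The lowest type has highest weight $(w+1,\dots,w+1)$ and occurs once; let $v_A$ be its highest weight vector. Every cochain $\alpha$ takes values in this type tensored with $V_A$. Let $\phi_A$ project $V_A$ onto its line of lowest charge $-m(w-m)$. Then the formula
\[
\phi_A\,\alpha(\zeta_A\wedge\gamma)=\theta_A(\alpha)(\gamma)\,v_A,\qquad \gamma\in{\textstyle\bigwedge^*}(\mathfrak l\cap\fp),
\]
defines an isomorphism $\theta_A$ of degree $-d_m$ from $H_A$ onto $\bigwedge(\omega_2,\dots,\omega_m)$.

Now let $A$ and $A'$ have lengths $a$ and $b$, and put $m=a+b$. The lowest charge in $V_A\otimes V_{A'}$ is $-m(w-m)-2ab$. Since $\dim(\fn'\cap\fu)=ab$, this charge occurs on a single line in $\bigwedge^*\fn'^\vee\otimes V_{A\cup A'}$. Projection onto that line is given by $\phi_{A\cup A'}$ and evaluation on a generator $\zeta'$ of $\bigwedge^{ab}(\fn'\cap\fu)$. Modulo $\mathfrak{so}_{2m}$, the vector $\zeta_A\wedge\zeta_{A'}\wedge\zeta'$ is a nonzero multiple of $\zeta_{A\cup A'}$. Under the maps $\theta$, therefore, \eqref{eq:res} is a constant times the restriction of forms from $\GL_m(\CC)$ to $\GL_a(\CC)\times\GL_b(\CC)$. The constant is nonzero provided that $\mathrm{ev}(v_{A\cup A'})$ is a nonzero multiple of $v_A\otimes v_{A'}$.

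By Frobenius reciprocity, $\mathrm{ev}$ is nonzero on the lowest type. All weights of that type have entries at most $w+1$ in absolute value. So its image is the lowest $\mathrm O(2a)\times\mathrm O(2b)$-type of $U_A\otimes U_{A'}$. Comparing the lines of weight $(w+1,\dots,w+1)$ gives the required nonvanishing.

The maps \eqref{eq:res} are coassociative, so the constants form a $\CC^\times$-valued $2$-cocycle on the simplex whose vertices are the possible ends of segments in $X$. This cocycle is a coboundary, and rescaling the $\theta_A$ removes it. The degrees agree because $d_a+d_b+\crs(A,A')=d_m$.
\end{proof}

\begin{lemma}\label{lem:tor}
In the three cases above, the polynomial $c_X=\sum_j\dim H_j(B(X))\,q^{d_{n_X}-j}$ equals $P_m^+$, $P_m^-$ and $F_m$, respectively. The homology lies in degrees $j\ge2m-1$ in the first case, and $j\ge\frac52m-2$ in the second.
\end{lemma}

\begin{proof}
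Let $\mathsf R$ be the algebra and $\mathfrak m$ its augmentation ideal. Put $t_0=t^2$ for $\mathsf R^-$, and $t_0=t$ otherwise. A product of elements of positive $t$-degrees $a$ and $b$ involves only $\xi_l$ with $l\le\max(a,b)$. Hence $\mathfrak m^2\subset t_0\mathsf R$. In the sequence
\[
0\to t_0\mathsf R\to\mathfrak m\to Q\to0,
\]
the first module is therefore free and the last is killed by $\mathfrak m$. As $t_0\notin\mathfrak m^2$, the connecting maps in $\operatorname{Tor}^{\mathsf R}(-,\CC)$ vanish. So the homology $H=\operatorname{Tor}^{\mathsf R}(\CC,\CC)$ of the bar complex satisfies
\[
H\cong\CC\oplus\CC t_0[1]\oplus Q[1]\otimes H,
\]
where $[1]$ raises degrees by one.

A basis of $Q$ in $t$-degree $m$ consists of the monomials containing $\xi_m$, or containing $\xi_{m-1}$ in the case of $\mathsf R^-$. With the shifts, the lowest degree of $Q[1]$ in $t$-degree $m$ is $2m$, $3m-2$ and $d_m+2m$, respectively, and $t_0[1]$ has degree $1$, $3$ and $2$. This gives the bounds on $j$. Replacing $j$ by $d_{n_X}-j$ gives \eqref{eq:PF}.
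\end{proof}

If $X$ is a single tile of rank at least three, let $B(X)$ be the dual of $H_X$, with degrees raised by one and zero differential, and define $c_X$ in the same way. In rank four, $c_X=q^4+q^5$ \cite[Lemme 3.14]{Clo}.

\begin{corollary}\label{cor:product}
Suppose that every edge of $\tau$ joins tiles of rank at most two. Then $D(\tau)$ is quasi-isomorphic to the dual of a shift of $\bigotimes_XB(X)$, with the blocked steps omitted from the differential. If no step is blocked, then
\begin{equation}\label{eq:product}
c_\tau=q^{\sum_{\{X,Y\}}M(X,Y)}\prod_Xc_X .
\end{equation}
\end{corollary}

\begin{proof}
An operator $h_{J\cup e}/h_J$ of positive degree kills constants. By Proposition~\ref{prop:bar}, $\bigoplus_J\bigotimes_AH_A$ is thus a subcomplex of $D(\tau)$ of the stated form. Its inclusion is a quasi-isomorphism by the Poincar\'e lemma. Formula \eqref{eq:product} follows from \eqref{eq:degree}, since $d_{a+b}=d_a+d_b+ab$.
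\end{proof}

\subsection{Blocks and inflation}
A tiling of size $n\ge2$ is a \emph{block} if each of $\frac32,\frac52,\dots,n-\frac12$ is enclosed by an arc. Define $W_n=\sum c_\tau$, summed over the blocks of size $n$. By Fact~\ref{fact:CL}, $W_n=0$ for $n<12$.

\begin{proposition}\label{prop:blocks}
Formula \eqref{eq:main} holds. Moreover, coefficientwise for $n\ge12$,
\[
W_n\ge a_n\,q^{n-1}\Pi_{(n-6)/2}\quad(n\text{ even}),\qquad W_n\ge a_{n-1}\,q^{2n-5}\Pi_{(n-7)/2}\quad(n\text{ odd}).
\]
\end{proposition}

\begin{proof}
A tiling is uniquely a sequence of translates of blocks, with a possibly empty trivial chain of depth zero before, between and after them. Segments in different parts have $\crs=0$ and $\nu=0$. So the modules $V_J$ and the polynomials $h_J$ factor over the parts, and $D(\tau)$ is the tensor product of the complexes of the parts. With $P=\sum P_m^+\bx_m$ and $W=\sum W_n\bx_n$, we get $\sum c_n\bx_n=P/(1-WP)$. Now \eqref{eq:PF} and \eqref{eq:inflation} give \eqref{eq:main}.

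For even $n$, take the blocks whose only nontrivial tile lies on $\{1,n\}$. For odd $n$, take those whose nontrivial tiles form a chain on $\{1,n-1\}$ and $\{2,n\}$. In $\bigotimes_XB(X)$ the summand $J=E$ consists of cycles. Whichever steps are blocked, the boundaries in it are sums of tensors with a decomposable factor. So the tensor product of the spaces of indecomposables is a quotient of the homology. Its contribution is the stated polynomial.
\end{proof}

\section{The highest and lowest terms of $W_n$}\label{sec:bounds}

\subsection{High degrees}
The \emph{excess} of a term $q^i\bx_n$ is $n(n-3)/2-i$. It is additive under multiplication. For a class in $H^j(D(\tau))$ it equals $j-2n$, and for a top-weight class in $H^k(\cA_g)$ it equals $g^2-g-k$.

\begin{proposition}\label{prop:high}
Every term of $W_n\bx_n$ has excess at least $10$.
\end{proposition}

\begin{proof}
Let $\tau$ be a block with a class of excess $\varepsilon$. Its trivial chains have positive depth, and those of odd depth have even length, since otherwise $D(\tau)=0$.

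\emph{Step 1: trivial chains.} Say that a tile $y$ \emph{freezes} an edge between two trivial tiles if $c_y$ is the midpoint of the edge and $L(\frac12,\pi_y)=0$. A step that merges trivial segments $A$ and $A'$ can be blocked only if some $C$ with $o(A,C)>0$ has both $\nu(A,C)$ and $\nu(A',C)$ odd. Then $C$ contains a tile that freezes the edge.

Filter $D(\tau)$ by the number of edges in $J$ that are frozen or join nontrivial tiles. As in Corollary~\ref{cor:product}, the graded pieces are quasi-isomorphic to sums of tensor products. The factors are the spaces $H_A$ of the nontrivial segments and, for each trivial chain $X$, the dual of a subquotient of $B(X)$. In this subquotient, each frozen edge is prescribed to be cut or uncut.

Let $X$ have length $m$, depth $D$ and $f$ frozen edges. If all $f$ are cut, the subquotient is a tensor product of $f+1$ bar complexes, and Lemma~\ref{lem:tor} applies. For any one edge there is an exact sequence
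\[
0\to(\text{uncut})\to(\text{unrestricted})\to(\text{cut})\to0 .
\]
By induction, prescribing an edge to be uncut instead of cut lowers the bound on the degree by at most one more. So the homology of the subquotient lies in degrees $j_X\ge2m-1-2f$ if $D$ is even, and $j_X\ge\frac52m-2-3f$ if $D$ is odd. It follows that
\begin{equation}\label{eq:gamma}
\gamma_X:=\tfrac12Dm+j_X-2m+3f\ \ge\ \begin{cases}m-2&D=1,\\ m-1&D=2,\\ m&D\ge3.\end{cases}
\end{equation}
In particular $\gamma_X\ge0$. Put $\gamma=\sum_X\gamma_X$.

\emph{Step 2: nontrivial tiles.} Let $N_a$ be the number of arcs, and $N_c$ the number of nontrivial tiles of odd rank. There is at least one nontrivial segment. By \eqref{eq:R} and \eqref{eq:degree}, we have $j\ge1+N_a+\crs(\tau)+\sum_Xj_X$, where $\crs(\tau)$ is the sum of $\crs$ over all pairs of pieces and $X$ runs over the trivial chains. Counting the integers inside each arc gives
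\[
\crs(\tau)=\tfrac12\sum_{\text{arcs}}(\text{length}-1)+\tfrac12\sum_{\text{points}}\text{depth}+\#\{\text{nested pairs of arcs}\}.
\]
For a nontrivial tile $x$ of rank $r=2p+\eta$, with arcs of lengths $w_1>\dots>w_p$, put
\[
\mu(x)=\sum_{l=1}^p\frac{w_l-7}2+\binom p2+\eta\Big(\frac p2-2\Big)-\begin{cases}3&\text{if $x$ freezes an edge,}\\0&\text{otherwise.}\end{cases}
\]
With $\mu=\sum_x\mu(x)$, the preceding formulas give
\begin{equation}\label{eq:excess}
\varepsilon\ge1+\mu+\gamma .
\end{equation}
A tile that freezes an edge has even rank, $w_1\ge17$ and $w_p\ge3$. In any tile the $w_l$ have the same parity, and they are even if $r$ is odd. With Fact~\ref{fact:CL}, this gives the following lower bounds.
\[
\begin{array}{c|cccccc}
r&2&3&4&5&6&\ge7\\ \hline
\mu(x)\ge&2&6&4&6&5&r
\end{array}
\]

\emph{Step 3: conclusion.} Suppose first that all nontrivial tiles have rank two. Then $\{1,\dots,11\}$ contains no right end of an arc. It thus contains at least $11-N_a$ trivial tiles, whose chains have distinct depths. By \eqref{eq:gamma}, $\gamma\ge8-N_a$, and so $\varepsilon\ge9+N_a\ge10$.

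Otherwise $n\ge20$, and by \eqref{eq:excess} we may assume $\mu\le8$. The ends of the arcs cut $[1,n]$ into $N_a$ intervals of odd depth and $N_a-1$ of even depth. Each of the $N_c$ central points creates one more interval. By \eqref{eq:gamma},
\[
\gamma\ge(n-2N_a-N_c)-(3N_a-1+2N_c)=n+1-\sum_x(5p+3\eta).
\]
The table shows that $5p+3\eta\le\frac52\mu(x)$ for $r\le4$, and that $5p+3\eta\le3\mu(x)$ for all $r$. If all ranks are at most four, then $\varepsilon\ge n+2-\frac32\mu\ge10$. If not, then $n\ge24$ and $\varepsilon\ge n+2-2\mu\ge10$.
\end{proof}

\subsection{Low degrees}
Let $\tau$ be a block, and suppose that its nontrivial tiles cover $s$ integers. Put
\[
\varphi(s)=s(4n-3s+2)/8 .
\]
This function is concave. Its values at $2$, $4$, $6$, $8$ and $n$ are $n-1$, $2n-5$, $3n-12$, $4n-22$ and $n(n+2)/8$. If a trivial tile has $s'$ of the $s$ integers on its left, define its \emph{imbalance} to be $|s'-s/2|$.

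\begin{lemma}\label{lem:low}
Let $\kappa$ be the number of pairs of trivial tiles in different segments of $J$, and let $\iota$ be the total imbalance. The degrees of $\bigotimes_AH_A$ satisfy
\[
d_n-j\ge\varphi(s)+\kappa+\iota .
\]
If the nontrivial tiles all have even rank, and do not form a single chain of rank two, then $\varphi(s)$ can be replaced by $\psi(s)=\varphi(s)+s/2-1$. In particular, $q^{n-1}$ divides $W_n$.
\end{lemma}

\begin{proof}
By \eqref{eq:degree}, $d_n-j\ge\sum R_A+\sum M(A,C)$. Pairs of trivial segments contribute $\kappa$. Mixed pairs contribute at least $s(n-s)/2+\iota$. Since $M(A,C)\ge n_An_C/2$, the nontrivial segments and their pairs contribute at least $\frac12(d_s-\sum\delta_A)$. For these segments $\delta_A\le n_A^2/4$, so $\sum\delta_A\le s^2/4$. This gives the first bound.

Under the extra hypothesis, either there are at least two nontrivial segments, or there is one and it has $\delta_A\le s^2/8$. In both cases $\sum\delta_A\le s^2/4-(s-2)$.
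\end{proof}

\begin{proposition}\label{prop:low}
Let $n\ge17$. Modulo $q^{3n-10}$,
\[
W_n\equiv\begin{cases}a_n\,q^{n-1}\Pi_{(n-6)/2}+a_{n-2}\,q^{3n-12}&\text{if $n$ is even,}\\
q^{2n-5}\big(a_{n-1}+(a_{n-1}^2-a_{n-1})q^2+a_n'(q+q^2)\big)\Pi_{(n-7)/2}&\text{if $n$ is odd.}\end{cases}
\]
If $n\in\{18,20,22\}$, then every exponent $i\le n+39$ of $W_n$ lies in
\[
(n-1+\Sigma)\cup(3n-12+\{0,3,4\}+\Sigma).
\]
\end{proposition}

\begin{proof}
Put $\beta=n+39$ for $n\in\{18,20,22\}$, and $\beta=3n-11$ otherwise. Let $\tau$ be a block such that $c_\tau$ has an exponent at most $\beta$. Let $m=n-s$ be its number of trivial tiles.

\emph{Step 1: the case $\beta=3n-11$.} Both $\varphi(7)$ and $\varphi(n)$ exceed $\beta$, so $s\le6$. Suppose that there are at least two trivial chains. If $s=3$, then $\kappa\ge(n-3)^2/4>\beta$. If $4\le s\le6$, then $\varphi(s)+\kappa\ge\varphi(s)+m-1>\beta$. So there is exactly one trivial chain.

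\emph{Step 2: the case $n\in\{18,20,22\}$.} By Fact~\ref{fact:CL}, all nontrivial tiles have even rank. So $s$ and $m$ are even, and the depth of a trivial tile has the parity of $s'$.

Suppose that the nontrivial tiles form a single chain of rank two. Their width is $n-s/2$, so $s/2$ is odd. The inequality $\varphi(s)\le\beta$ and Fact~\ref{fact:CL} leave only $s=2$, $s=6$ and $(n,s)=(18,14)$. In the last case the width is $11$ and no step is blocked. Then $c_\tau=q^{28}F_7\equiv q^{56}$ modulo $q^{58}$, and $56\in17+\Sigma$. We set this block aside.

Otherwise Lemma~\ref{lem:low} applies with $\psi$. For $n=18$ we have $s\le14$, because all nontrivial tiles have rank two and so cannot cover $8,\dots,11$. Concavity of $\psi$ now gives $s\le6$ or $(n,s)=(18,8)$. Suppose that there are at least two trivial chains.
\begin{itemize}
\item If $s=8$, then $\psi(8)+\kappa\ge53+9>\beta$.
\item If $s=6$, then either $\kappa\ge2(m-2)$, or the chains have lengths $1$ and $m-1$. In the second case both have even depth, so $\iota\ge m$. Either way, $\psi(6)+\kappa+\iota\ge5n-26>\beta$.
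\item If $s=4$, then the chains with $s'=1,3$ have even length, and hence all chains do. So $\kappa\ge2(m-2)$ and $\iota\ge2$, which gives $\psi(4)+\kappa+\iota\ge4n-14>\beta$.
\end{itemize}
Again there is exactly one trivial chain.

\emph{Step 3: the product formula applies.} We now have $s\le8$ and a single trivial chain, of length $m\ge10$. Each nontrivial tile has width at least $11$, so it meets both sides of this chain. By symmetry, half of the tile lies on each side. So all nontrivial ranks are even, the trivial chain has depth $s/2$, and all nontrivial centers are within $\frac32$ of $(n+1)/2$. There is at most one tile of rank at least four. If there is one, there is at most one other nontrivial tile. Hence Corollary~\ref{cor:product} applies, and pairs of nontrivial segments do not contribute to $h_J$.

Suppose that $J$ contains all trivial edges with midpoint within $\frac32$ of $(n+1)/2$. Then $\nu(A,C)$ is even for every trivial $A$, so no step starting from $J$ is blocked. For any other $J$, Lemma~\ref{lem:low} gives
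\[
d_n-j\ge\varphi(s)+(m^2-9)/4\ge(n^2-33)/4>\beta+1 .
\]
So \eqref{eq:product} is valid up to the exponent $\beta$. In that range $c_\tau=q^{sm/2}ZP_m^\pm$, where the sign is $(-1)^{s/2}$ and $Z$ is the part of \eqref{eq:product} that involves only nontrivial chains. The case $(n,s)=(18,8)$ is now excluded, since $q^9$ divides $P^+_{10}$ and $\psi(8)+9>\beta$.

\emph{Step 4: evaluation.} In what follows, further terms of $P^\pm_m$ contribute only exponents greater than $\beta$.

Let $n$ be odd. Then $m$ is odd, so the sign is $+$ and $s=4$. The relevant part of $P^+_{n-4}$ is $\Pi_{(n-7)/2}$. Two tiles of rank two must lie on $\{1,n-1\}$ and $\{2,n\}$. They give $Z=F_2=q^3$ if they come from the same eigenform, and $Z=q^5$ otherwise. A tile of rank four gives $Z=q^4+q^5$. This proves the formula for odd $n$.

Let $n$ be even. For $s=2$ we get $a_nq^{n-1}(\Pi_{(n-6)/2}+q^{2n-8}\Pi_{(n-8)/2})$. For $s=4$ the two arcs are nested, so $Z$ is $q^4$ or $q^4+q^5$. The relevant part of $P^+_{n-4}$ is $q^{n-5}\Pi_{(n-8)/2}$, so the exponents lie in $3n-9+\{0,1\}+\Sigma$.

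For $s=6$ we get $q^{3n-18}Z\,\Pi_{(n-10)/2}$. A chain of three tiles, necessarily of weight $n-2$, has $Z=F_3=q^6+q^9+q^{10}$. All other blocks with $s=6$ have exponents at least $\psi(6)=3n-10$. If $n\le22$, then Fact~\ref{fact:CL} excludes tiles of higher rank here, and $a_{n-2}=1$. As widths are odd, the only other possibility is three nested arcs, with $Z=q^9$. This proves the remaining claims.
\end{proof}

\section{Computations on the cohomology of $\cA_g$}\label{sec:computations}

\subsection{The top-weight cohomology for $g\le17$}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Formula \eqref{eq:main} is part of Proposition~\ref{prop:blocks}. For $n\le17$, every nontrivial tile has rank two and width $11$ or $15$. All such tiles have half-integral centers and nonzero central $L$-values. So no step is blocked, and \eqref{eq:product} applies.

A block is determined by the sets $L_{11}$ and $L_{15}$ of left ends of its arcs of lengths $11$ and $15$. It contributes zero exactly when it has a trivial chain of odd depth and odd length, or of even depth and length $2$. Table~\ref{tab:blocks} lists the other blocks. The exponent in \eqref{eq:product} is a sum over pairs of pieces in different chains. Two points contribute $1$. A point and an arc contribute $1$ if the point is inside the arc, and $2$ if not. Two arcs contribute $2$ if they are nested, and $3$ if they cross. We have substituted $F_1=q$, $F_2=q^3$ and $P_1^+=P_2^-=P_4^-=1$. Summing the table gives the stated $W_n$.
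\end{proof}

\begin{table}[h]
\begin{tabular}{|c|c|c|l||c|c|c|l|}
\hline
$n$&$L_{15}$&$L_{11}$&$c_\tau$&$n$&$L_{15}$&$L_{11}$&$c_\tau$\\ \hline
12&$\emptyset$&1&$q^{11}P^-_{10}$&17&$\emptyset$&1,2,3,4,5,6&$q^{30}F_6P_5^+$\\
13&$\emptyset$&1,2&$q^{21}P_9^+$&17&$\emptyset$&1,4,5,6 $*$&$q^{78}F_3P_5^+$\\
14&$\emptyset$&1,2,3&$q^{24}F_3P_8^-$&17&$\emptyset$&1,6&$q^{95}P_5^+$\\
15&$\emptyset$&1,2,3,4&$q^{28}F_4P_7^+$&17&1&6 $*$&$q^{71}P_9^+$\\
15&$\emptyset$&1,4&$q^{63}P_7^+$&17&1&4,6 $*$&$q^{75}P_8^-$\\
16&$\emptyset$&1,2,3,4,5&$q^{30}F_5P_6^-$&17&1&2,3,6 $*$&$q^{78}P_6^+$\\
16&$\emptyset$&1,2,4,5&$q^{67}P_6^+$&17&1&2,3,4,6 $*$&$q^{62}F_3P_6^-$\\
16&1&$\emptyset$&$q^{15}P_{14}^-$&17&1,2&$\emptyset$&$q^{29}P_{13}^+$\\
16&1&2 $*$&$q^{50}P_{10}^+$&17&1,2&3 $*$&$q^{52}P_{10}^-$\\
16&1&2,4&$q^{59}P_8^-$&17&1,2&3,4&$q^{50}P_9^+$\\
16&1&2,3,4&$q^{39}F_3P_8^+$&&&&\\ \hline
\end{tabular}
\medskip
\caption{The blocks of size at most $17$ with $c_\tau\ne0$. A starred entry also stands for its mirror image.}\label{tab:blocks}
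\end{table}

\begin{remark}
There are two independent checks on Theorem~\ref{thm:B}. For $g\le7$ it agrees with \cite{BBCMMW}. For $10\le g\le17$ it gives $b_g(-1)=0$. This is forced by \eqref{eq:inflation} and the vanishing of the homological Euler characteristics of $\GL_n(\ZZ)$ for $n>10$ \cite{Hor}.
\end{remark}

\subsection{Results for $g\ge18$}
Write the right side of \eqref{eq:main} as $(1-\sum_nG_n\bx_n)^{-1}$. Thus
\[
G_n=W_n+q^{n-1}W_{n-1}+\begin{cases}\Pi_{(n-3)/2}&\text{if $n\ge3$ is odd,}\\0&\text{otherwise,}\end{cases}
\]
and $b_g\bx_g$ is the sum of all ordered products of terms $G_n\bx_n$ of total size $g$. There is no cancellation. Since $G_1=G_2=G_4=0$,
\begin{equation}\label{eq:two}
b_g\equiv G_g+2q^{3g-9}G_{g-3}\pmod{q^{5g-25}} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By \eqref{eq:two}, $b_g\equiv G_g$ modulo $q^{3g-10}$. Apply Proposition~\ref{prop:low} to $W_g$ and $W_{g-1}$.
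\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
\emph{Vanishing.} The excesses of $\Pi_r\bx_{2r+3}$ lie in $\Sigma$, because $\Pi_r$ is palindromic of degree $r(2r+3)$. The excess of $\bx_1$ is $-1$. By Proposition~\ref{prop:high}, all excesses of $G_n\bx_n$ therefore lie in $\{0,5\}\cup\ZZ_{\ge9}$. This set is closed under addition, which gives the vanishing for $k>g^2-g$ and in case (1).

Let $g$ be odd. The exponents in (2) and (3) are at most $3g-11$, so Theorem~\ref{thm:C} applies. They do not occur in $\Pi_{(g-3)/2}$. In case (3), this is because an exponent of $\Pi_{(g-3)/2}$ that is congruent to $1$ modulo $4$ is either at most $2g-5$, or is a sum of at least five terms and so at least $65$. The second summand in Theorem~\ref{thm:C} has exponents in $2g-5+\{0,1,2\}+\Sigma$. This set avoids $2g-1$, $2g+3$ and $2g+7$. It meets $\cG$ only in $40$, and only for $g=19$.

Let $g$ be even. If $g\ge24$, the exponents in (4) are at most $3g-11$, and Theorem~\ref{thm:C} shows that they do not occur. Let $g\in\{18,20,22\}$. Then $a_{g-2}=1$ and $a'_{g-1}=0$. Apply Proposition~\ref{prop:low} to $W_g$ and $W_{g-1}$, and Lemma~\ref{lem:low} to $W_{g-3}$ and $W_{g-4}$. By \eqref{eq:two}, every exponent $i\le g+39$ of $b_g$ satisfies
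\[
i-g+1\in\Sigma\cup(2g-11+\{0,3,4\}+\Sigma).
\]
Since $2g-11\ge25$, only $0,5,9,13,14\in\Sigma$ matter in the second set, and only the multiples of $4$ matter in $\cG$. Reduction modulo $4$ shows that the second set meets $\cG$ only in $2g-8$.

\emph{Nonvanishing.} Call an exponent \emph{allowed} if the theorem asserts that it occurs. Write $\langle a,b\rangle=\{a,a+4,\dots,b\}$. The exponents of $\Pi_r$ are the union of the sets $\langle l(2l+3),\,l(4r+3-2l)\rangle$ for $0\le l\le r$. Recall that $a_k>0$ for even $k\ge16$.

Let $g=2r+3$ with $r\ge8$. By Proposition~\ref{prop:blocks}, $b_g\ge\Pi_r+q^{4r+3}\Pi_{r-2}$. Sorted by residue modulo $4$, the exponents of $b_g$ thus include
\[
\begin{array}{l}
0,\quad 4r+8,\quad\langle44,16r-20\rangle;\\
\langle5,4r+1\rangle,\quad\langle4r+17,12r-15\rangle,\quad\langle65,20r-35\rangle;\\
\langle14,8r-2\rangle,\quad\langle4r+30,16r-30\rangle,\quad\langle90,24r-54\rangle;\\
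\langle27,12r-9\rangle,\quad\langle4r+47,20r-49\rangle.
\end{array}
\]
These contain every allowed $i\le16r-17$, and $16r-17\ge4g+27$.

Let $g=2r+6$ with $r\ge6$. The terms $W_g$, $q^{3g-9}G_{g-3}$ and $q^{g-1}W_{g-1}$ give
\[
b_g\ge q^{g-1}\big((1+q^{4r+4})\Pi_r+q^{4r+5}\big).
\]
So the values of $i-g+1$ include
\[
\begin{array}{ll}
0,\quad4r+4,\quad\langle44,20r-16\rangle;&\quad\langle5,8r+5\rangle,\quad\langle65,20r-35\rangle;\\
\langle14,12r+2\rangle,\quad\langle90,24r-54\rangle;&\quad\langle27,16r-5\rangle .
\end{array}
\]
For $r\ge7$ these contain every allowed value up to $16r-4$. In particular, every allowed $i\le3g+52$ occurs. For $r=6$ they contain every allowed value up to $77$ except $57$ and $61$.

We now treat $g=18,19,20$. The excesses still to be found are $0$, $5$ and $9,\dots,40$, together with $57$ and $61$ for $g=18$, and $41$ and $42$ for $g=20$. We drop the symbols $\bx_n$ from the notation. By Theorem~\ref{thm:B}, the excesses of $G_{12}$ are
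\[
11,13,14,16,18,19,21,22,25,27,29,30,34,38,43 .
\]
Those of $G_{13}$ include $0$, $5$, $52$, $56$, and every integer from $9$ to $42$ other than
\[
11,19,23,25,32,36,40,41 .
\]
The excesses of $G_3$, $G_5$ and $G_7$ are $\{0\}$, $\{0,5\}$ and $\{0,5,9,14\}$, and $35$ is an excess of $G_{11}$. Adding excesses, all of the required values are supplied by the following products:
\[
\begin{array}{ll}
g=18:&G_{13}G_5,\quad G_{12}G_3^2;\\
g=19:&G_{13}G_3^2,\quad G_{12}G_7,\quad G_{11}G_5G_3;\\
g=20:&G_{13}G_7,\quad G_{12}G_5G_3.
\end{array}
\]

Finally let $g\ge21$, and assume the theorem for $g-3$. Multiplication by $G_3\bx_3$ preserves excess and gives $b_g\ge q^{3g-9}b_{g-3}$. Conditions (2)--(4) for $g-3$ exclude no exponent above $g+36$ if $g$ is odd, and none above $61$ if $g$ is even. So every allowed $i\ge4g+28$ occurs if $g$ is odd, and every allowed $i\ge3g+53$ occurs if $g$ is even. The smaller allowed exponents were found above.
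\end{proof}

\end{document}
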